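\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Sw}{\mathrm{Sw}}

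\begin{document}
\title[Exceptional APN polynomials]{Exceptional APN polynomials of algebraic degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polynomial over a finite field of characteristic two is exceptional APN if it is almost perfect nonlinear on infinitely many extensions of that field. Aubry, McGuire and Rodier conjectured in 2010 that every such polynomial is equivalent to a Gold or a Kasami monomial. So far this has been verified only under restrictions on the degree or on the leading terms. In this paper we prove the conjecture for all polynomials which are not quadratic. More precisely, we show that a non-quadratic polynomial of degree $\delta$ which is APN on a field with at least $9\delta^{13/3}$ elements is extended affine equivalent to a Kasami monomial. The proof determines the possible monodromy groups of the associated exponential sums, and it depends on the classification of finite simple groups.
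\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $q$ be a power of $2$ and let $\F_Q$ be a finite extension of $\F_q$. A polynomial $f\in\F_q[X]$ is \emph{almost perfect nonlinear} (APN for short) on $\F_Q$ if the equation
\[f(x+a)+f(x)=b\]
has at most two solutions in $\F_Q$ for all $a\in\F_Q^*$ and $b\in\F_Q$. APN functions give optimal resistance to differential cryptanalysis, and they correspond to double-error-correcting binary codes; see \cite{CCZ}. We call $f$ \emph{exceptional APN} if it is APN on infinitely many extensions of $\F_q$.

The \emph{weight} of an integer is the number of ones in its binary expansion, and the \emph{algebraic degree} of $f$ is the largest weight of an exponent of $f$. We say that $f$ is \emph{affine}, respectively \emph{quadratic}, if its algebraic degree is at most one, respectively at most two. Two polynomials $f,g\in\F_q[X]$ are \emph{extended affine equivalent} (EA-equivalent) if
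\[f=A_1\circ g\circ A_2+A_3\]
with affine $A_1,A_2,A_3\in\F_q[X]$, where $A_1$ and $A_2$ permute $\F_q$. This is a special case of the CCZ-equivalence of \cite{CCZ}.

Up to equivalence, the known exceptional APN polynomials are the \emph{Gold} monomials $X^{r+1}$ and the \emph{Kasami} monomials $X^{r^2-r+1}$, where $r$ is a power of $2$. Aubry, McGuire and Rodier \cite{AMR} conjectured that every exceptional APN polynomial is CCZ-equivalent to one of them. The earlier results can be divided into three groups.
\begin{enumerate}
\item \emph{Monomials.} Here the conjecture was proved by Hernando and McGuire \cite{HM}, who completed the work of Janwa, McGuire and Wilson \cite{JMW}.
\item \emph{Odd degree.} By \cite{AMR}, the degree must be a Gold or a Kasami exponent. These two cases have been studied in a series of papers; see for example \cite{DJ,FOR}.
\item \emph{Even degree.} Degrees $2e$ with $e$ odd are treated in \cite{AMR}; see also \cite{BS}. Much less is known for degrees divisible by $4$. There are results for degree $4e$ under conditions on $e$ \cite{Ca,Ro2}, and for some other degrees when the second coefficient is non-zero \cite{AHI}.
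\end{enumerate}

We prove the following result, which places no condition on the shape of the degree or on the coefficients.

\begin{theorem}\label{thm:main}
Let $f\in\F_q[X]$ be a polynomial of degree $\delta$ which is not quadratic. If $f$ is APN on an extension $\F_Q$ of $\F_q$ with $Q\ge 9\delta^{13/3}$, then $f$ is EA-equivalent to $X^{r^2-r+1}$ for some power $r\ge4$ of $2$.
\end{theorem}

\begin{corollary}\label{cor:main}
Every exceptional APN polynomial is quadratic or EA-equivalent to a Kasami monomial. In particular, the conjecture of Aubry, McGuire and Rodier holds in every degree, odd or even, of weight at least three.
\end{corollary}

We do not treat quadratic polynomials, so this paper does not prove the whole conjecture. It reduces it to polynomials of the form $\sum c_{ij}X^{2^i+2^j}$.

Our plan resembles the one used by Csajb\'ok, Marino, Polverino and Zhou \cite{CMPZ} for MRD codes. They express the extremal property as the absence of rational points on a hypersurface, outside the zeros of a Moore determinant. Then they control its components by comparing a global numerical identity with local data. For APN functions the hypersurface is that of \cite{JMW,Ro1}. Their identity, B\'ezout's theorem, is hard to apply to it when the degree is even, because the section at infinity is not reduced. We therefore take a Fourier transform, which removes the even exponents. The Euler--Poincar\'e formula then takes the place of B\'ezout's theorem, and Swan conductors take the place of intersection numbers.

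The resulting sheaves are the Airy sheaves of \v{S}uch \cite{Su}, whose structure theory is the model for Proposition \ref{prop:structure}. For monomials, the finiteness of their monodromy was studied by Rojas-Le\'on \cite{RL} and decided by Katz and Tiep \cite{KT1}, who also related moments to components of varieties \cite{KT2}. The use of slopes to exclude small representations is taken from this line of work; see \cite[Section 2]{AKNOT}.

The paper is arranged as follows. In Section \ref{sec:pre} we attach a symplectic group to $f$, derive a criterion for $f$ not to be APN, and exclude translation symmetries. In Section \ref{sec:class} we list the possible groups and eliminate all but $\PSU_3(r)$. In Section \ref{sec:kasami} we show that this group forces $f$ to be equivalent to a Kasami monomial.

\section{Exponential sums and Airy sheaves}\label{sec:pre}

Throughout, $k$ is the algebraic closure of $\F_q$, $v$ is an indeterminate and $\K$ is the algebraic closure of $k(v)$. Sheaves have coefficients in $\overline{\mathbb Q}_\ell$, with $\ell$ odd, unless stated otherwise.

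For polynomials over an algebraically closed field of characteristic two, write $g\sim h$ if $g+h=w^2+w$ for some polynomial $w$. Each class contains exactly one polynomial all of whose exponents are odd. For odd $e$ define $h_e(z)$ by
\[h(z+T)\sim\sum_{e\text{ odd}}h_e(z)T^e.\]
In terms of Hasse derivatives, $h_e(z)=\sum_{j\ge0}h^{[2^je]}(z)^{2^{-j}}$. If $h$ has leading term $aX^d$ and $\binom de$ is odd, it follows that
\begin{equation}\label{eq:lead}
h_e(z)=az^{d-e}+\text{terms with smaller exponents in }\Z[1/2].
\end{equation}

Let $I$ and $P$ be the inertia and wild inertia groups at infinity of the affine line with coordinate $u$. Let $I^s$ and $I^{s+}$ be the upper ramification groups, and let $\cL_c$ be the character of $\pi_1(\A^1)$ given by $y^2+y=cu$. We use the following standard facts, which also hold for coefficients of odd characteristic; see \cite[Chapters 1, 2 and 8]{Ka}.
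\begin{enumerate}[label=(R\arabic*)]
\item The product of a slope and its multiplicity is an integer. The sum of these products is the Swan conductor $\Sw$.
\item For rational $s>0$ we have $[P,I^s]\subseteq I^{s+}$. The $I$-orbit of a non-trivial character of $I^s/I^{s+}$ has length equal to the odd part of the denominator of $s$. For $s=1$ these characters are the restrictions of the $\cL_c$.
\item A lisse sheaf $M$ on a smooth curve $Y$ has Euler characteristic $\chi_c(Y,M)=\chi_c(Y)\dim M-\sum\Sw(M)$, summed over the missing points. A connected tame \'etale cover of $\A^1$ is trivial.
\end{enumerate}

Let $h$ have odd degree $D+1\ge3$. The \emph{Airy sheaf} $V(h)$ is the first cohomology of the family of curves $y^2+y=h(x)+ux$ over the $u$-line. It is a symplectic representation of $\pi_1(\A^1)$ of dimension $D$, and it is the Fourier transform of the Artin--Schreier sheaf of $h$. We need three of its properties; see \cite{La,Su} for the first two.
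\begin{enumerate}[label=(A\arabic*)]
\item All slopes of $V(h)$ equal $1+1/D$. Hence $V(h)$ is irreducible under $I$.
\item $V(h)\otimes\cL_c\cong V(h)$ if and only if $h(X+c)\sim h(X)$.
\item $H^1_c(\A^1,\End V(h))=0$. Hence $\Sw(\End V(h))=D^2-1$.
\end{enumerate}
For (A3), the cohomology of $V(h)^{\otimes2}$ is, up to a shift, that of the Artin--Schreier sheaf of $h(x)+h(y)+u(x+y)$ on $\A^3$. Integrating over $u$ first leaves the constant sheaf on the line $x=y$. So only $H_c^2$ survives, and it has dimension one.

Now let $f\in\F_q[X]$ be non-quadratic and without affine terms. Write $f=\sum_e L_e(X^e)$, where $e\ge3$ is odd and $L_e=\sum_jb_{ej}X^{2^j}$. Then
\[vf\sim F:=\sum_e a_e(v)X^e,\qquad a_e(v)=\sum_j(b_{ej}v)^{2^{-j}}.\]
Put $d=\deg F$ and $D=d-1$, so that $D\ge6$. Let $V=V(F)$, taken over $\K$. Let $G\le\Sp(V)$ be the Zariski closure of the image of $\pi_1(\A^1_{\K})$.

\subsection{Links with fourth moments}

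Let $N$ be an irreducible subgroup of $\Sp(V)$. We call an irreducible $N$-constituent of $V\otimes V$ \emph{distinguished} if it has multiplicity one and is stable under the normalizer of $N$ in $\GL(V)$. The trivial constituent is always distinguished.

\begin{proposition}\label{prop:moment}
Let $f$ have degree at most $\delta$ and be APN on $\F_Q$, where $Q\ge9\delta^{13/3}$. Let $N$ be an irreducible subgroup of $G$ which is normal in the normalizer of $G$ in $\GL(V)$. Then $V\otimes V$ has at most two distinguished $N$-constituents.
\end{proposition}

\begin{proof}
Put
\[\Phi=f(X)+f(Y)+f(Z)+f(X+Y+Z).\]
The APN property says that all $\F_Q$-rational zeros of $\Phi$ are zeros of $(X+Y)(X+Z)(Y+Z)$, the Moore determinant of $X+Y$ and $X+Z$. Suppose that $\Phi$ has an absolutely irreducible factor over $\F_Q$ other than these three planes. By \cite{CM} it has at least $Q^2-\delta^2Q^{3/2}-5\delta^{13/3}Q\geq Q^2/9$ rational zeros. At most $3\delta Q$ of them lie on the planes, a contradiction.

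Let $R=Q^n$, where $n>\delta$ is prime. No further factor of $\Phi$ is defined over $\F_R$. A rational point outside the planes therefore lies on two conjugate components, and $\Phi$ has $3R^2+O(R)$ zeros over $\F_R$. For $u,w\in\F_R$ put
\[S(u,w)=\sum_{x\in\F_R}(-1)^{\mathrm{Tr}(wf(x)+ux)}.\]
The sum of all $S(u,w)^4$ is $R^2$ times the number of zeros of $\Phi$, and $S(0,0)=R$. Hence
\begin{equation}\label{eq:moment}
\sum_{w\ne0}\sum_uS(u,w)^4=2R^4+O(R^3).
\end{equation}

On $\cU=\{(u,w)\colon a_d(w)\ne0\}$ the function $-S$ is the trace function of a lisse sheaf $\cV$, pure of weight one, whose restriction to $\A^1_\K$ is $V$. The group $\pi_1(\A^1_\K)$ is normal in $\pi_1(\A^1_{\F_q(v)})$, which maps onto $\pi_1(\cU)$. So the arithmetic monodromy group of $\cV$ normalizes $G$, and hence $N$.

Three distinguished constituents would give a decomposition $\cV\otimes\cV=M_1\oplus M_2\oplus M_3\oplus M_4$ over $\F_q$. Here $M_1,M_2,M_3$ are geometrically irreducible, and no two summands share a geometric constituent. Let $t_i$ be the trace function of $M_i$. By Deligne's theorem \cite{De}, the sum of $t_i\overline{t_j}$ over $\cU(\F_R)$ is $O(R^{7/2})$ for $i\ne j$, and it is $R^4+O(R^{7/2})$ for $i=j\le3$. It is non-negative for $i=j=4$. Thus the left-hand side of \eqref{eq:moment} is at least $3R^4-O(R^{7/2})$, which is impossible for large $n$.
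\end{proof}

\subsection{Polynomials with a translation symmetry}

By (A2), the linear characters in $\End V$ come from translations which preserve $F$. For quadratic $f$ there are many such translations, and they vary with $v$. The next result shows that they cannot vary in any other case.

\begin{proposition}\label{prop:translation}
Let $f\in k[X]$ be non-quadratic, and let $z\in\K$ satisfy $vf(X+z)\sim vf(X)$. Then $z\in k$ and $f(X+z)+f(X)$ is constant.
\end{proposition}

\begin{proof}
Let $f=\sum c_mX^m$ have algebraic degree $w\ge3$. For $x\in\K$ and $i\in\Z$ write $x_i=x^{2^i}$. For a finite set $J\subset\Z$ put $m_J=\sum_{i\in J}2^i$ and $t_{j,J}=(c_{2^{-j}m_J})^{2^j}$, where $c_m=0$ for $m\notin\Z$. The hypothesis says that for every finite non-empty $B\subset\Z$,
\begin{equation}\label{eq:EB}
\sum_{j}\ \sum_{A\ne\emptyset,\ A\cap B=\emptyset}t_{j,A\cup B}\,v_j\prod_{i\in A}z_i=0.
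\end{equation}
If $z\in k$, then the coefficient of each $v_j$ vanishes, and $f(X+z)+f(X)$ is constant.

Assume $z\notin k$. There is an integer $s$ such that $z$ and $y=v_s$ are both separating variables of $k(y,z)$. We shift the index $j$ so that \eqref{eq:EB} holds with $y_j$ in place of $v_j$. We still have $t_{j,J}\ne0$ if and only if $t_{0,J-j}\ne0$. Put $\theta=dz/dy\ne0$.

Consider a relation $\sum e_{ij}z_iy_j=0$ over $k$ in which all indices are at least $b$. Taking the $2^b$-th root and differentiating gives
\begin{equation}\label{eq:diff}
\sum_ie_{ib}z_i=\theta^{2^b}\sum_je_{bj}y_j.
\end{equation}
Since $y$ and $z$ are transcendental over $k$, the least $z$-index of a non-zero relation equals its least $y$-index.

\smallskip
\emph{Step 1: two additive relations.} Among the $w$-sets $J$ with $t_{0,J}\ne0$, choose one whose largest element $p$ is maximal. Let $B$ be a $(w-1)$-set containing $p$. Then \eqref{eq:EB} is a relation of the above kind. Only indices $j\ge0$ occur in it, by the maximality of $p$. So \eqref{eq:diff} applies with $b=0$ and gives
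\[\alpha_B(z)=\theta\,\alpha'_B(y),\qquad \alpha_B(z)=\sum_{i\notin B}t_{0,B\cup\{i\}}z_i.\]
Here $\alpha_B'(y)=\sum_jt_{j,B\cup\{0\}}y_j$ if $0\notin B$, and $\alpha'_B=0$ if $0\in B$.

In particular $\alpha_B=0$ when $0\in B$. As $w\ge3$, it follows that $t_{0,J'}=0$ for every $w$-set $J'$ containing $0$ and $p$. Hence only positive indices occur in any $\alpha_B$ or $\alpha'_B$.

Take distinct $i_1,i_2\in J\setminus\{p\}$. The polynomial $\alpha_{J\setminus\{i_1\}}$ involves $z_{i_1}$ but not $z_{i_2}$, and the opposite holds for $\alpha_{J\setminus\{i_2\}}$. Thus there are additive polynomials $\alpha,\beta,\alpha',\beta'$ over $k$, with only positive indices, such that
\begin{equation}\label{eq:two}
\alpha(z)=\theta\alpha'(y),\qquad\beta(z)=\theta\beta'(y),
\end{equation}
and $\alpha,\beta$ are linearly independent. Then $\alpha',\beta'$ are linearly independent as well.

\smallskip
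\emph{Step 2: $\theta\in k$.} After a change of basis, the lowest term of $\alpha$ is $z_b$, with $b\ge1$, and all indices of $\beta$ exceed $b$. Put $m=2^b$. The relation $\alpha(z)\beta'(y)+\beta(z)\alpha'(y)=0$ has least $z$-index $b$. So all indices of $\alpha'$ and $\beta'$ are at least $b$. Let $\lambda$ and $\mu$ be the coefficients of $y_b$ in $\beta'$ and $\alpha'$, respectively. By \eqref{eq:diff},
\[\lambda\alpha(z)+\mu\beta(z)=\theta^m\beta'(y)=\theta^{m-1}\beta(z).\]
If $\lambda=0$, then $\theta\in k$. Otherwise replace $\alpha,\alpha'$ by $\lambda\alpha+\mu\beta$, $\lambda\alpha'+\mu\beta'$. We obtain
\[\beta(z)=\theta\beta'(y),\qquad\alpha'(y)=\theta^{m-1}\beta'(y),\qquad\alpha(z)=\theta^m\beta'(y).\]
Suppose that $|\theta|>1$ at some place of $k(y,z)$.

First let $|y|\le1$, with residue $\bar y$. From $|\beta'(y)|<|\alpha'(y)|\le1$ we get $\beta'(\bar y)=0$, and so $|\beta'(y)|=|y-\bar y|^m$. If $\alpha'(\bar y)=0$, then $|\alpha'(y)|\le|y-\bar y|^m$, which is false. Hence $|\alpha'(y)|=1$ and $|\alpha(z)|=|\theta|>1$. Thus $|z|>1$, contrary to $|\beta(z)|=|\theta|^{2-m}\le1$.

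Now let $|y|>1$. Then $|z|>1$, and $|\beta'(y)|=|\theta|^\sigma$ for some rational $\sigma>0$. The numbers
\[\frac{\deg\alpha'}{\deg\beta'}=1+\frac{m-1}{\sigma},\qquad\frac{\deg\alpha}{\deg\beta}=1+\frac{m-1}{\sigma+1}\]
are powers of $2$ greater than one. So $\sigma$ and $\sigma+1$ are both $2$-adic units, which is impossible. Therefore $\theta$ has no poles, and $\theta\in k$.

\smallskip
\emph{Step 3: the contradiction.} By \eqref{eq:two} and Step 2, the point $(z,y)$ lies on a one-dimensional algebraic subgroup of $\mathbb G_a^2$. Hence $z=z^*+L(\xi)$ and $y=y^*+L'(\xi)$, where $z^*,y^*\in k$, the element $\xi$ is transcendental over $k$, and $L,L'$ are non-zero additive polynomials.

Filter $k[\xi_i\colon i\in\Z]$ by the weight of the exponents of $\xi$. The associated graded ring is the exterior algebra on the $\xi_i$. The linear forms $Z_i=L(\xi)^{2^i}$ are linearly independent, and so are the forms $Y_j=L'(\xi)^{2^j}$. Fix a $(w-2)$-subset $B$ of $J$. Then the tensor
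\[\sum_j\ \sum_{i,i'\notin B,\ i\ne i'}t_{j,B\cup\{i,i'\}}\,Y_j\otimes Z_i\otimes Z_{i'}=\sum_{a,b,c}\tau_{abc}\,\xi_a\otimes\xi_b\otimes\xi_c\]
is non-zero, and it satisfies $\tau_{abc}=\tau_{acb}$ and $\tau_{abb}=0$.

The weight two parts of \eqref{eq:EB} for the sets $B\cup\{i'\}$ give $\tau_{abc}=\tau_{bac}$. So $\tau_{abc}$ is symmetric, and it vanishes when two indices agree. The weight three part of \eqref{eq:EB} for $B$ now reads
\[0=\sum_a\sum_{b<c}\tau_{abc}\,\xi_a\wedge\xi_b\wedge\xi_c=3\sum_{a<b<c}\tau_{abc}\,\xi_a\wedge\xi_b\wedge\xi_c.\]
Hence every $\tau_{abc}$ is zero, a contradiction.
\end{proof}

We call $f$ \emph{reduced} if it has no affine terms and $f(X+z)+f(X)$ is non-constant for every $z\in k^*$.

\section{Classification of the monodromy groups}\label{sec:class}

From now on $f$ is non-quadratic and reduced. Our aim is the following result.

\begin{theorem}\label{thm:class}
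If $f$ satisfies the hypothesis of Proposition \ref{prop:moment}, then $G$ is finite and has an irreducible normal subgroup $\PSU_3(r)$, where $r\ge4$ is even and $D=r(r-1)$.
\end{theorem}

The main tool is that $V$ is a smallest representation of $G$ in every characteristic other than two.

\begin{lemma}\label{lem:small}
Let $M$ be an irreducible representation of $G$ with $\dim M<D$. Suppose that $M$ is algebraic over $\overline{\mathbb Q}_\ell$, or that $G$ is finite and $M$ is defined over an algebraically closed field of odd characteristic. Then $M\cong\cL_c$ for some $c$. Moreover, every non-trivial constituent of $\End V$ has dimension at least $D$.
\end{lemma}

\begin{proof}
By (A1) the slopes of $M$ are at most $1+1/D$. A slope $s>1$ of multiplicity $m$ would satisfy $0<m(s-1)<1$, contrary to (R1). So all slopes are at most $1$. By (R2) there is a $c$ such that $M\otimes\cL_c$ has a slope less than $1$. Then $\chi_c(\A^1,M\otimes\cL_c)>0$, so $M\otimes\cL_c$ has non-zero coinvariants. Hence $M\cong\cL_c$. The last assertion follows from (A2) and Proposition \ref{prop:translation}.
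\end{proof}

\begin{proposition}\label{prop:structure}
Either the identity component $G^\circ$ is an irreducible simple algebraic group, or $G$ is finite and has a unique component $E$, which is irreducible.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:small}, a $G$-stable subalgebra of $\End V$ of dimension at most $D$ consists of scalars. Let $N$ be a normal subgroup of $G$. Its linear span is a semisimple algebra, whose centre has dimension at most $D$. So the span is a full matrix algebra, of dimension $a^2$ say, and its commutant has dimension $(D/a)^2$. One of these two numbers is at most $D$. Therefore every normal subgroup of $G$ is irreducible or contained in $\{\pm1\}$.

Suppose that $G$ is finite and has a non-central solvable normal subgroup. A minimal one, $N$, is irreducible, so it is an extraspecial $2$-group with centre $\{\pm1\}$. Then $\End V$ is a direct sum of lines indexed by $W=N/\{\pm1\}$. The $2$-group $P$ fixes a non-zero element of $W$. Let $O$ be its $G$-orbit.

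The lines indexed by $O$ span a summand of $\End V$. It is induced from a character $\cL$, of order at most two, on the connected \'etale cover $Y\to\A^1$ with fibre $O$. This character is non-trivial, because $V$ is irreducible. Let $Y$ have genus $g$ and $n\ge1$ points at infinity. By (A3) and (R3),
\[0=\chi_c(Y,\cL)=2-2g-n-\textstyle\sum\Sw(\cL).\]
Thus $g=0$. Then $\cL$ is wildly ramified somewhere, and so $n=1$. This means that $I$ is transitive on $O$. Its normal subgroup $P$ therefore acts trivially on $O$, and $|O|=1$ by (R3). This contradicts Lemma \ref{lem:small}.

Now let $N=G^\circ$ if $G$ is infinite, and let $N$ be the product of the components of $G$ otherwise. Then $N$ is irreducible. It is a central product of $t$ simple algebraic groups or $t$ quasisimple groups. These factors are permuted transitively, since each orbit generates an irreducible subgroup. So $V=V_1\otimes\dots\otimes V_t$, where the $V_i$ are self-dual of the same type.

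We have $t<2^t\le D$. Applying Lemma \ref{lem:small} to the permutation representation on the factors shows that $t$ is a power of $2$. If $t$ were even, $V$ would be an orthogonal $N$-module. Hence $t=1$.
\end{proof}

\subsection{The infinite case}

\begin{proposition}\label{prop:infinite}
If $G$ is infinite, then $V\otimes V$ has at least three distinguished $G^\circ$-constituents.
\end{proposition}

\begin{proof}
Let $\lambda=\sum\lambda_i\omega_i$ be the highest weight of $V$. As $V$ is symplectic, $\lambda$ takes an odd value on the sum of the positive coroots. This excludes type $D_4$, so the group of diagram automorphisms fixing $\lambda$ has order at most two. Two nodes interchanged by it contribute an even number to that value. Hence the group fixes a node $i$ with $\lambda_i\ne0$.

Let $\alpha_i$ be the corresponding simple root. The modules of highest weight $0$, $2\lambda$ and $2\lambda-\alpha_i$ are distinct, as $D>2$. Each occurs once in $V\otimes V$ and is stable under the normalizer of $G^\circ$.
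\end{proof}

\subsection{The finite case}

\begin{proposition}\label{prop:finite}
If $G$ is finite, then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $(E,D)$ is $(\PSU_3(3),6)$, $(2.J_2,6)$ or $(2.G_2(4),12)$.
\item $E=\PSU_n(r)$ with $r$ even and $n\ge3$ odd, and $V$ is the Weil representation of degree $(r^n-r)/(r+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $S=E/Z(E)$. Then $|Z(E)|\le2$ and $S\le G/Z(G)\le\Aut(S)$, and $V$ is a faithful irreducible symplectic $E$-module of dimension $D\ge6$. By Lemma \ref{lem:small}:
\begin{itemize}
\item[$(*)$] In characteristic other than two, $E$ acts trivially in every representation of $G$ of degree less than $D$.
\end{itemize}
In particular $D\le m(S)$, where $m(S)$ is the least degree of a complex representation of $\Aut(S)$ that is non-trivial on $S$. We go through the finite simple groups. All data on individual groups are taken from \cite{ATLAS}.

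\smallskip
\emph{Alternating groups $A_n$, $n\ge7$.} Here $D\le n-1$. The non-trivial irreducible characters of $2.A_n$ of degree between $6$ and $n-1$ are the deleted permutation character and the characters of degree $8$ of $2.A_9$. They are orthogonal.

\smallskip
\emph{Sporadic groups and the Tits group.} The only symplectic irreducible characters of $S$ or $2.S$ of degree at most $m(S)$ are those of $2.J_2$ of degrees $6$ and $14$. If $E=2.J_2$, then $G$ has a representation of degree $6$ or $12$ that is non-trivial on $E$. So $D=6$.

\smallskip
\emph{Groups of Lie type in odd characteristic.} Let $\mathbf G$ be the corresponding adjoint algebraic group. The automorphisms of $S$ induced by algebraic automorphisms of $\mathbf G$ form a normal subgroup of $\Aut(S)$ with cyclic quotient, and they act on the Lie algebra of $\mathbf G$. By Lemma \ref{lem:small}, the image of $G$ in this quotient has order at most two. So $(*)$ gives $D\le2\dim\mathbf G$. It gives $D\le\dim\mathbf G$ if the field is prime and $S\ne G_2(3)$.

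The smallest character degrees \cite{Lu,TZ}, together with $D\ge6$ and $|Z(E)|\le2$, leave only
\[\PSL_2(9),\quad\PSU_3(3),\quad\PSp_4(3),\quad\PSp_6(3),\quad G_2(3).\]
For these groups $D$ is at most $6$, $8$, $10$, $21$ and $28$, respectively. The only symplectic character in these ranges is the one of degree $6$ of $\PSU_3(3)$.

\smallskip
\emph{The remaining groups of Lie type in characteristic two, with $E=2.S$.} The groups with a multiplier of even order are as follows. The last row gives the degrees of the faithful irreducible characters of $2.S$ which do not exceed $m(S)$.
\[
\begin{array}{cccccccc}
\PSL_3(4)&\PSU_6(2)&\Sp_6(2)&\Omega_8^+(2)&{}^2B_2(8)&G_2(4)&F_4(2)&{}^2E_6(2)\\\hline
10&-&-&8&-&12&52&-
\end{array}
\]
The characters of degree $10$ are not real, and those of degrees $8$ and $52$ are orthogonal. This leaves $2.G_2(4)$.

\smallskip
\emph{The remaining groups of Lie type over $\F_r$, $r$ even, with $E=S$.} The groups $\GL_n(r)$, $\Sp_{2n}(r)$, $\mathrm O^\pm_{2n}(r)$ and $F_4(r)$ have no symplectic irreducible characters \cite{TV,Vi,Ze}. The same then holds for $\SL_n(r)$ and $\Omega^\pm_{2n}(r)$. Indeed, a symplectic character of $\SL_n(r)$ would induce to a sum of an odd number of distinct characters of $\GL_n(r)$, one of which is symplectic. For $\Omega^\pm_{2n}(r)$, the induced character is multiplicity-free and all its constituents are orthogonal \cite{Vi}, so it cannot be symplectic.

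For the other exceptional groups, the non-trivial characters of smallest degree are listed in \cite{Lu}. They extend to $\Aut(S)$. For $G_2(r)$ this holds because the character is unique and $\Out(S)$ is cyclic. In the other cases they are invariant and unipotent, and \cite{Ma} applies. So $V$ affords one of them. For ${}^2B_2(r)$ and ${}^2F_4(r)$ they are not real. For $G_2(r)$ the degree $r^3\pm1$ is odd. For ${}^3D_4$, $E_6$, ${}^2E_6$, $E_7$ and $E_8$ they are unipotent characters in the principal series, which are orthogonal \cite{BC}.

Finally let $S=\PSU_n(r)$. The unipotent Weil character, of degree $(r^n+(-1)^nr)/(r+1)$, extends to $\Aut(S)$ by \cite{Ma}. So $V$ is a Weil representation \cite{TZ}. The other Weil characters have odd degree, so $V$ is the unipotent one. For even $n$ it lies in the principal series and is orthogonal. This leaves (b).
\end{proof}

\subsection{The unitary groups of dimension at least five}

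\begin{proposition}\label{prop:unitary}
In case (b) with $n\ge5$, the module $V\otimes V$ has at least three distinguished $E$-constituents.
\end{proposition}

\begin{proof}
We use the well-known dual pair $H\times\SU_n(r)$, where $H=\GU_2(r)$. By \cite{Ge}, the function
\[\omega(h,g)=(-r)^{\dim\ker(h\otimes g-1)}\]
is a character of this group, and the character of $V$ is
\[\chi(g)=\frac{(-1)^n}{r+1}\sum_{\zeta^{r+1}=1}(-r)^{\dim\ker(g-\zeta)}.\]
Write $\omega=\sum_\alpha\alpha\otimes\Theta_\alpha$, where $\alpha$ runs over the irreducible characters of $H$. Let $\Theta^\circ_\alpha$ be $\Theta_\alpha$ with its trivial constituents removed.

The character $\sum\alpha(1)\Theta_\alpha$ is the permutation character on $\F_{r^2}^n$. By Witt's theorem, $\SU_n(r)$ has $r+1$ orbits on vectors and $r^4+(r^2+1)r+1$ orbits on ordered pairs of vectors. Hence $\sum\alpha(1)\Theta_\alpha^\circ$ has norm
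\begin{equation}\label{eq:norm}
r^4+r^3-r^2-r=|H|=\sum\alpha(1)^2.
\end{equation}
Since $|\omega(h,1)|\le r^n$ for $h\ne1$, we have
\[\Theta_\alpha(1)\ge r^{2n}/|H|-r^n\ge r^n/3>r+1.\]
So each $\Theta_\alpha^\circ$ is non-zero. By \eqref{eq:norm} these characters are irreducible and pairwise distinct.

Let $T=\GU_1(r)\times\GU_1(r)\le H$. Averaging $\omega$ over $T$ gives $\chi^2$. So $\Theta_\alpha^\circ$ occurs in $\chi^2$ with multiplicity $\langle\alpha|_T,1\rangle$.

The group $H/Z(H)\cong\SL_2(r)$ has exactly one non-trivial rational irreducible character $\alpha_3$ of degree $r\pm1$, namely the one attached to a torus character of order three. Its character table gives $\langle\alpha_3|_T,1\rangle=1$. Diagonal automorphisms of $\SU_n(r)$ fix every $\Theta_\alpha$. Field automorphisms permute the $\Theta_\alpha$ as they permute the $\alpha$. Therefore $1$, $\Theta_1^\circ$ and $\Theta^\circ_{\alpha_3}$ are distinguished.
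\end{proof}

\subsection*{Proof of Theorem \ref{thm:class}}
We apply Proposition \ref{prop:moment} with $N=G^\circ$ or $N=E$. By Proposition \ref{prop:infinite}, $G$ is finite. In case (a) of Proposition \ref{prop:finite}, the irreducible constituents of $V\otimes V$ have degrees $1,14,21$ or $1,65,78$ \cite{ATLAS}, so all three are distinguished. Hence (b) holds, and $n=3$ by Proposition \ref{prop:unitary}. Since $\PSU_3(2)$ is solvable, $r\ge4$.\qed

\section{Characterization of the Kasami monomials}\label{sec:kasami}

\subsection{Main result of this section}

\begin{theorem}\label{thm:kasami}
If $G$ is as in Theorem \ref{thm:class}, then $f=L\big((X+\beta)^d\big)+A$, where $d=r^2-r+1$, $\beta\in\F_q$, the polynomial $L\in\F_q[X]$ is additive and $A\in\F_q[X]$ is affine.
\end{theorem}

We recall the structure of $S=\PSU_3(r)$. A Sylow $2$-subgroup $U$ has order $r^3$ and meets its other conjugates trivially. Its centre $Z$ has order $r$, equals its Frattini subgroup and contains all its involutions. The quotient $N_S(U)/U$ is cyclic of order dividing $r^2-1$. Its subgroup of order $r-1$ acts on $U/Z\cong\F_{r^2}$ as $\F_r^*$. The preimage in $U$ of an $\F_r$-line of $U/Z$ is abelian.

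The restriction of $V$ to $U$ is a sum of irreducible modules $W_1,\dots,W_{r-1}$ of dimension $r$, one for each non-trivial character of $Z$. Each $\End W_i$ is the regular representation of $U/Z$. For a subgroup $Y$ of $S$, write $\pm Y$ for $Y\times\{\pm1\}$.

\begin{lemma}\label{lem:inner}
We have $G\le\pm S$.
\end{lemma}

\begin{proof}
Bars denote images in $\Aut(S)$. The group $\Out(S)$ is an extension of a group of order $1$ or $3$ by a cyclic group, and its irreducible characters have degree at most two. By Lemma \ref{lem:small}, $[\bar G:S]\le2$. Suppose that equality holds. The corresponding character of $G$ is some $\cL_c$ with $c\ne0$. Hence $\bar I^1\not\le S$.

Write $\bar I=\bar P\rtimes C$, where $C\le S$ is cyclic of odd order. As $V$ is irreducible under $I$, its restriction to $P$ has $r-1$ constituents of dimension $r$, and $r-1$ divides $|C|$. The group $\bar P\cap S$ is not abelian, since otherwise these constituents would have dimension at most two. We may assume that it lies in $U$. Then $\bar I$ normalizes $U$. The image of $\bar P\cap S$ in $U/Z$ is an $\F_r$-subspace which is not contained in a line. So $\bar P\cap S=U$, and the constituents of $P$ are the $W_i$.

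An element of $\bar P\setminus U$ acts on $N_S(U)/U$ as the $r$-th power map, and it centralizes the image of $C$. So $|C|=r-1$. The same element acts on $U/Z$ as a semilinear involution, which fixes exactly $r$ characters. Therefore each $\End W_i$ is a sum of $r$ linear and $D/2$ two-dimensional irreducible $P$-modules.

Let $M=\bigoplus_i\End W_i$, and let $M'\subset M$ be the sum of these two-dimensional modules. Then $\dim M'=(r-1)D$. Elements of $\bar P\setminus U$ are not scalar on any of them. Since $[P,I^1]\subseteq I^{1+}$, Schur's lemma shows that all slopes of $M'$ exceed $1$. Each irreducible $I$-constituent of $M'$ has dimension at most $2(r-1)$, and its Swan conductor exceeds its dimension. Hence
\[\Sw(M)\ge(r-1)D+D/2.\]

On the other hand, by (R2) the group $I^{1+1/D}$ acts on the $W_i$ by $r-1$ distinct characters. So all slopes of $\End V/M$ equal $1+1/D$, and (A3) gives
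\[\Sw(M)=D^2-1-(D^2-rD)(1+1/D)=(r-1)(D+1).\]
Thus $D/2\le r-1$, which is false for $r\ge4$.
\end{proof}

Next we let $F$ degenerate at a place of $k(v)$. Let $\Omega$ be a complete algebraically closed non-archimedean field of characteristic two, and let $h\in\Omega[X]$ have odd degree. For a disc $\Delta=\{x\colon|x-x_0|\le|\lambda|\}$ put
\[\nu=\max_e|h_e(x_0)\lambda^e|.\]
If $\nu=1$, let $h_\Delta$ be the reduction of $\sum_eh_e(x_0)\lambda^eT^e$. We call $\Delta$ \emph{stationary} if $\nu=1$ and $\deg h_\Delta\ge3$, and we then call $\deg h_\Delta$ its \emph{degree}. The next lemma is semistable reduction for the curve $y^2+y=h(x)$; compare \cite{LM} in mixed characteristic.

\begin{lemma}\label{lem:stable}
The stationary discs are pairwise disjoint and finite in number. The first cohomology of $y^2+y=h(x)$ is canonically the direct sum of the first cohomology groups of the curves $y^2+y=h_\Delta(T)$.
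\end{lemma}

\begin{proof}
If $\nu<1$, the double cover splits over $\Delta$. If $\nu=1$, the Gauss valuation of $\Delta$ has one extension, with residue curve $y^2+y=h_\Delta(T)$. If $\nu>1$, it has one extension with a purely inseparable residue extension, so the residue curve is rational. Hence the components of positive genus of a semistable model correspond to the stationary discs.

For a fixed centre, $\nu$ increases strictly with the radius. So no stationary disc contains another one. Moreover, the cover splits exactly over a disjoint union of open discs, and therefore the dual graph of the model is a tree. The assertion follows from \cite{BL}.
\end{proof}

\begin{lemma}\label{lem:nodeg}
Let $\beta_0\in\K$ satisfy $F_{r+1}(\beta_0)=0$. Then $F_e(\beta_0)^d/a_d^e\in k$ for every odd $e\ge3$.
\end{lemma}

\begin{proof}
Fix a non-trivial absolute value on $\K$, and let $\hat\K$ be the completion. It suffices to show that $|F_e(\beta_0)|^d\le|a_d|^e$.

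Put $u_0=F_1(\beta_0)$. Let $\Delta_1,\dots,\Delta_n$ be the stationary discs of $F+u_0X$, with centres $x_j$ and radii $\rho_1\ge\dots\ge\rho_n$. The linear coefficient of $F+u_0X$ at $\beta_0$ vanishes, so one of these discs contains $\beta_0$. Its degree is not $r+1$. If $n=1$, its degree is $d$ by Lemma \ref{lem:stable}, which gives the required inequalities. So assume $n\ge2$. We shall show that every $\Delta_j$ has degree $r+1$, which is a contradiction.

Put $u=u_0+\varepsilon$, and give $\hat\K(\varepsilon)$ the Gauss norm with $|\varepsilon|=1/\rho_1$. The residue field is a rational function field $k(\eta)$, where $\eta$ is the residue of a constant multiple of $\varepsilon$. Let $\Gamma$ be the absolute Galois group of the completion, let $\Gamma_0$ be its inertia subgroup, and let $H$ and $H_0$ be their images in $G$.

Each $\Delta_j$ is stationary for $F+uX$, with the same degree. By counting dimensions there are no other stationary discs. So Lemma \ref{lem:stable} gives a decomposition $V=V_1\oplus\dots\oplus V_n$ of $\Gamma$-modules. Let $\chi_j$ be the character of $\Gamma$ given by $y^2+y=\varepsilon x_j$. On $\Delta_j$ we have added $\varepsilon x_j+\varepsilon(x-x_j)$ to the equation, so there are two cases.
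\begin{itemize}
\item If $\rho_j<\rho_1$, the second term reduces to zero, and $\Gamma$ acts on $V_j$ by the scalar $\chi_j$.
\item If $\rho_j=\rho_1$, the second term reduces to a non-zero multiple of $\eta T$. Then $V_j\otimes\chi_j$ is an Airy sheaf on the $\eta$-line, and so $V_j$ is irreducible.
\end{itemize}
Thus $H_0$ acts by signs on each $V_j$, and it is an elementary abelian central subgroup of $H$. Modulo the elements acting by signs on each $V_j$, the group $H$ is a quotient of $\pi_1(\A^1_k)$. So $H$ has no non-trivial quotient of odd order.

For $j\ne1$ we have $|\varepsilon(x_j-x_1)|>1$, because the discs are disjoint. As $\eta$ is not a square in $k(\eta)$, the character $\chi_j\chi_1$ is non-trivial on $\Gamma_0$. Hence $H_0$ is not scalar, and $V_1$ is a full eigenspace of $H_0$. By Lemma \ref{lem:inner}, $H$ centralizes an involution of $S$. After conjugation we get $H\le\pm N_S(U)$. Therefore $H\le\pm U$ and $H_0\le\pm Z$.

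The eigenspace $V_1$ is thus a sum of some of the $W_i$. Being irreducible under $H$, it is a single $W_i$. Since $\End W_i$ is the regular representation of $U/Z$, the group $H$ maps onto $U/Z$, and hence onto $U$. So every irreducible $H$-constituent of $V$ has dimension $r$. The first case above cannot occur, and each $V_j$ has dimension $r$. This means that each $\Delta_j$ has degree $r+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kasami}]
The binary expansion of $d$ is $1+r+2r+\dots+r^2/2$. So $\binom de$ is odd for $e=r+1$, $d-r$ and $d-2r$. By \eqref{eq:lead}, $F_{r+1}$ has a zero $\beta_0\in\K$. Choose $\alpha$ with $\alpha^d=a_d$ and put $z=\alpha\beta_0$. By Lemma \ref{lem:nodeg} there is a monic $g\in k[T]$ of degree $d$ such that $F\sim g(\alpha X+z)$ up to a linear term. In other words,
\[a_e=\alpha^eg_e(z)\qquad\text{for all odd }e\ge3.\]

Take an absolute value on $\K$ with $|v|<1$. Then $|\alpha|<1$, and every non-zero $|a_e|$ has the form $|v|^{2^i}$ with $i\in\Z$. Suppose that $|z|>1$. By \eqref{eq:lead},
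\[|a_{d-r}|=|a_d||z/\alpha|^r,\qquad|a_{d-2r}|=|a_d||z/\alpha|^{2r}.\]
Then three distinct powers of $2$ form an arithmetic progression, which is impossible. So $z$ has a residue $\bar z\in k$.

For odd $e$ with $3\le e<d$, the ratio $e/d$ is not a power of $2$. Hence $|a_e|\ne|\alpha|^e$, and $g_e(\bar z)=0$. Thus $g(T+\bar z)\sim T^d$ up to a linear term. With $\beta=(z+\bar z)/\alpha$ we get
\[F\sim a_d(X+\beta)^d\quad\text{up to a linear term.}\]

Comparing coefficients gives $a_{d-r}=a_d\beta^r$ and $a_{d-2r}=a_d\beta^{2r}$. (The only even exponent that could contribute is $10$, when $d=13$, and $\binom{13}{10}$ is even.) So $a_da_{d-2r}=a_{d-r}^2$ is additive in $v$. The coefficients of its terms of weight two are the $2\times2$ minors formed from the coefficients of $a_d$ and $a_{d-2r}$. These must vanish, so $a_{d-2r}/a_d\in\F_q$ and $\beta\in\F_q$. Hence every exponent of $f(X+\beta)$ of weight at least two has odd part $d$, as claimed.
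\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
The elements $z\in k$ for which $f(X+z)+f(X)$ is constant form a finite group $\Lambda$, which is Galois-stable over $\F_q$. The constant is an additive function of $z$. Interpolate it by an additive polynomial $A'$ of degree less than $|\Lambda|$, and put $L'=\prod_{z\in\Lambda}(X+z)$. Both polynomials lie in $\F_q[X]$. Since $f+A'$ is invariant under translation by $\Lambda$, we have
\[f=g\circ L'+A''\]
with $A''\in\F_q[X]$ affine and $g\in\F_q[X]$ reduced and non-quadratic.

As $f$ is APN on $\F_Q$, we have $\Lambda\cap\F_Q=\{0\}$. So $L'$ permutes $\F_Q$, and $g$ is APN on $\F_Q$. By Theorems \ref{thm:class} and \ref{thm:kasami}, $g=L((X+\beta)^d)+A$ with $d=r^2-r+1$.

Suppose that $L$ does not permute $\F_Q$, and write $Q=2^n$. Then the APN function $L(x^d)$ takes its values in a hyperplane, and each of its derivatives is two-to-one onto that hyperplane. It is therefore a perfect nonlinear map $\F_2^n\to\F_2^{n-1}$. By \cite{Ny} this forces $n\le2$, a contradiction. Thus $L$ and $L'$ permute $\F_Q$, and hence also $\F_q$. So $f$ is EA-equivalent to $X^d$.\qed

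\subsection{Open problems}

For quadratic $f$, the module $\End V$ is a sum of linear characters, so the argument of Section \ref{sec:class} does not apply. By Corollary \ref{cor:main}, the conjecture of Aubry, McGuire and Rodier is equivalent to a positive answer to the following question.

\begin{question}
Is every quadratic exceptional APN polynomial CCZ-equivalent to a Gold or a Kasami monomial?
\end{question}

The classification of finite simple groups is used only in Proposition \ref{prop:finite}, and it is not needed in the monomial case \cite{HM}.

\begin{question}
Can Theorem \ref{thm:class} be proved without the classification of finite simple groups?
\end{question}

\end{document}
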